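\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Learning mixtures of strongly log-concave distributions\\ with polynomial score matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider mixtures of $k$ unknown strongly log-concave distributions in $d$ dimensions, observed through Gaussian noise. The components have no parametric form and may overlap arbitrarily. For every fixed $k$ and noise level, we show that a diffusion model whose scores are fitted by polynomial least squares learns the mixture to total variation error $\eps$ in time quasi-polynomial in $d$, $1/\eps$ and the norm of the means. When the noisy components have small overlap, we also cluster them in quasi-polynomial time, even if their means, covariances and many further moments coincide. Quasi-polynomially many samples are necessary, and the earlier bounds we know of are exponential in $d$. If the components are translates of a fixed number of unknown shapes, we allow any number of them, at a cost quasi-polynomial in the inverse of the smallest weight.

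These results follow from one structural theorem: under such a mixture, every Gaussian smoothing of a bounded function is close to a single polynomial of polylogarithmic degree.
\end{abstract}

\section{Introduction}

A mixture model describes a population made of a few homogeneous groups. Since the work of Dasgupta \cite{Das99}, the algorithmic theory has mostly taken each group to be Gaussian. A fixed number of Gaussians can now be learned in polynomial time with no separation assumption \cite{MV10,BS10,BDJ22}. These algorithms depend on the fact that a Gaussian is determined by its mean and covariance.

\paragraph{Mixtures beyond Gaussians}
Log-concavity is the standard way to say that a group is homogeneous without fixing its form, and mixtures of log-concave distributions have been studied for twenty years \cite{KSV05,AM05}. The known algorithms either estimate the density in low dimension, or cluster in high dimension when the means or covariances are far apart. This leaves out overlapping components. It also leaves out many separated ones, because two log-concave distributions can be almost disjoint and still share their first $\Omega(\log d)$ moments (Section~\ref{sec:lower}). In these cases all bounds we know of are exponential in $d$, even for two smooth, strongly log-concave components.

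\begin{center}
\emph{Can high-dimensional mixtures be learned and clustered efficiently\\ without a parametric model for the components?}
\end{center}

\noindent We give quasi-polynomial algorithms for any fixed number of strongly log-concave components.

\paragraph{Diffusion models as a nonparametric tool}
Chen, Kontonis and Shah \cite{CKS25} learned well-conditioned Gaussian mixtures by approximating the score with a piecewise polynomial and running a diffusion sampler. They asked which other problems yield to this combination of diffusion and low-degree approximation. Their pieces come from estimates of the means and covariances, and their polynomials come from the closed form of the Gaussian score. Neither is available here. We show that the score is nevertheless close to one polynomial on the whole space.

\subsection{Our results and techniques}

Write $\gamma_s=\mathcal N(0,s\,\Id)$. Throughout, $d\ge2$, $\kappa,R\ge1$ and $\eps\le1/2$. Algorithms are given the numerical parameters, and running times count real arithmetic operations and Gaussian draws.

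\begin{definition}
A probability measure on $\R^d$ is \emph{$\kappa$-strongly log-concave} ($\kappa$-SLC) if it has a density $e^{-V}$ on an affine subspace, with $V(x)-|x|^2/2\kappa$ convex and possibly infinite. A \emph{$(k,\kappa,R)$-mixture} is a probability measure $\mu=\sum_{i\le k}\lambda_i\mu^i$ in which each $\mu^i$ is $\kappa$-SLC and has mean of norm at most $R$.
\end{definition}

Examples of SLC measures are a Gaussian conditioned on an arbitrary convex set, a posterior with Gaussian prior and log-concave likelihood, and any marginal of these. A Gaussian mixture with covariances between $\alpha\,\Id$ and $\beta\,\Id$, as in \cite{CKS25}, has the form $\mu*\gamma_1$ after scaling, with $\kappa=\beta/\alpha$.

\begin{theorem}[Learning without separation]\label{thm:learn}
Let $\mu$ be a $(k,\kappa,R)$-mixture, $q=\mu*\gamma_1$ and $\Lambda=k\kappa\log(4dR/\eps)$. Using $\exp(\Lambda^{O(k^2)})$ samples from $q$ and as much time, one can construct with probability $0.9$ a sampler whose law is within total variation $\eps$ of $q$. The sampler runs within the same time bound.
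\end{theorem}

No lower bound on the weights is needed. Given noiseless samples from $\mu$, one can add noise of variance $\sigma^2\le1$ and apply the theorem with $\kappa/\sigma^2$ and $R/\sigma$.

The next theorem assumes only that some classifier, however complicated, can identify the component from a noisy sample.

\begin{theorem}[Clustering from small overlap]\label{thm:cluster}
Let $X$ be drawn from a $(k,\kappa,R)$-mixture with weights at least $\lambda$. Let $J$ be its component and $Z\sim\gamma_1$. Suppose some function $\mathsf c$ has $\Pr[\mathsf c(X+Z)\ne J]\le\delta$, where $\delta\le c\lambda^2/(k^2\kappa)$. From unlabeled samples of $X$, in time $d^{O(r)}$ with $r=(k\kappa\log(4dR))^{O(k)}\log(1/\delta)$, one can find with probability $0.9$ a randomized classifier that recovers $J$ from $X$, up to renaming, with error $O(k\kappa\delta/\lambda)$.
\end{theorem}

For both tasks, $d^{\Omega(\log d)}$ samples are necessary already for $k=\kappa=2$ (Proposition~\ref{prop:lower}). Next, the exponent in Theorem~\ref{thm:learn} can be tied to the number of \emph{shapes} instead of the number of components.

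\begin{theorem}[Many components]\label{thm:many}
Let $\mu$ be a mixture of any number of components, each with weight at least $\lambda$ and mean of norm at most $R$, and each a translate of one of $k$ unknown $\kappa$-SLC measures. Then the conclusion of Theorem~\ref{thm:learn} holds with $\Lambda=k\kappa\log(4dR/\eps\lambda)$.
\end{theorem}

For $k=1$ this extends the quasi-polynomial learnability of Gaussian location mixtures \cite{DK20,GKL25} to an unknown, nonparametric noise law. The structural result behind all three theorems is the following.

\begin{theorem}[Polynomial approximation under mixtures]\label{thm:approx}
Let $q$ be as in Theorem~\ref{thm:learn} and $0<\eta\le1$. For every measurable $u:\R^d\to[-1,1]$ there is a polynomial $F$ of degree $(k\kappa\log(4dR)/\eta)^{O(k)}\log(1/\eps)$ with $\|u*\gamma_\eta-F\|_{L^2(q)}\le\eps$.
\end{theorem}

\paragraph{What remains open}
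Our running times are doubly exponential in a power of $k$, and for Gaussian components the parametric algorithms are faster. We do not know whether this dependence is necessary. We also do not treat components that are log-concave but not strongly so.

\subsection{Related work}

\paragraph{Learning mixtures}
Mixtures of univariate log-concave densities can be learned efficiently \cite{CDSS13,CL26}. In high dimension, non-Gaussian components can be clustered when their means are separated \cite{KSV05,AM05,KSS18,LL22} or when they are separated by quadratic statistics \cite{BK20,BX26}. General estimators for $\mu*\gamma_1$ have sample bounds exponential in $d$ \cite{SG20}. For Gaussian location mixtures see \cite{DK20,GKL25,TH26}. Our pigeonhole argument over scales follows Moitra and Valiant \cite{MV10}.

\paragraph{Diffusion models and spectral clustering}
The reduction from sampling to score estimation is standard \cite{BDDD24,RP25}. The closest end-to-end results are \cite{CKS25,GKL25}. Cole and Lu \cite{CL24} obtain statistical guarantees by assuming that the log-density has a good neural network approximation. Spectral clustering of nonparametric mixtures was analyzed in \cite{SWY15}, spectral embeddings from noisy copies of a sample in \cite{HWGM21}, and the spectral gap of mixtures in \cite{KLV25}. Our clustering algorithm is of this type. What we add is that a quasi-polynomial space of features suffices.

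\paragraph{Approximation under one log-concave measure}
Bizeul and Klartag \cite{BK25} studied polynomial regression under log-concave measures. They have announced Gaussian-rate approximation for a single strongly log-concave measure, as reported in \cite[Appendix A]{LMV26}; see also \cite{CGMV26}. We claim no novelty for the case $k=1$ of Theorem~\ref{thm:approx}. The one-measure estimate that we need is proved in Section~\ref{sec:back} from a computation of Klartag and Putterman \cite{KP23}. Our contribution is the passage to mixtures.

\section{Technical overview}

\paragraph{Running the heat flow backwards}
By duality, Theorem~\ref{thm:approx} says that a signed measure $gq$ whose low moments vanish is almost erased by a little noise. Vanishing moments easily imply that it is erased by noise of variance $\poly(d,\kappa,R)$. We must therefore carry smallness from high noise down to low noise. Under one SLC measure, a log-convexity inequality does this. Under a mixture, the contributions of different components can cancel at high noise without cancelling at low noise.

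\paragraph{Enveloping or splitting}
We lower the noise gradually. As long as a set of components is close in Wasserstein distance, we show that a single SLC density dominates all of them pointwise, up to a factor $e^L$ with $L$ only polylogarithmic in $d$. The one-measure inequality then applies. Once the set has spread out, it splits into two parts that barely overlap. These cannot cancel, so each part is small separately and we recurse.

The two steps pull in opposite directions. The envelope requires closeness at some noise level, but it gives smallness only at a \emph{higher} level, where the parts must still be far apart. We show that distances cannot collapse that quickly: halving the relative Fisher information, when it is large, takes a relative increase in the noise of order $1/\log^2d$.

\paragraph{Approximating the score}
The score is a ratio of convolutions, so Theorem~\ref{thm:approx} does not apply to it directly. Let $K$ be the operator that adds a little noise and resamples from the posterior. Every function in its range is a convolution. We prove that $(\Id-K)^n$ makes a regularized score exponentially small, so the score is close to the range of $K$.

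\section{Diffusion sampling and other preliminaries}

\subsection{Notation and standard facts}

The letters $C,c$ denote positive absolute constants. We identify measures with their densities. For a signed measure $\xi$, let $\xi_s=\xi*\gamma_s$ and $\|\xi\|=\int|\xi|$. The Euclidean norm of a vector or tensor is $|\cdot|$, and $\cP_r$ is the space of polynomials of degree at most $r$. We write $I(\rho\|\nu)=\E_\rho|\nabla\log(\rho/\nu)|^2$ and fix
\[
\Theta=k\kappa\log(4dR)>2,\qquad \tau=c/\log^2(4d).
\]
Given a probability measure $\nu$, put $P_su=u*\gamma_s$ and $Q_sg=(g\nu)_s/\nu_s$. Thus $Q_sg(y)=\E[g(X)\mid X+\sqrt sZ=y]$ for $X\sim\nu$. The maps $P_s:L^p(\nu_s)\to L^p(\nu)$ and $Q_s:L^p(\nu)\to L^p(\nu_s)$ are contractions, and are adjoint to each other.

\begin{fact}[\cite{BGL14,CW01}]\label{fact}
If $\nu$ is $\beta$-SLC, then
\[
\Var_\nu f\le\beta\,\E_\nu|\nabla f|^2,\qquad \KL(\rho\|\nu)\le\tfrac\beta2I(\rho\|\nu),\qquad W_2^2(\rho,\nu)\le2\beta\,\KL(\rho\|\nu),
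\]
and $1$-Lipschitz functions are sub-Gaussian with variance proxy $\beta$. Moreover $\nu_s=e^{-V_s}$ with $\Id/(\beta+s)\preceq\nabla^2V_s\preceq\Id/s$.

If $\nu$ is only log-concave, then $0\preceq\nabla^2V_s\preceq\Id/s$, the law of $X$ given $X+\sqrt sZ$ is $s$-SLC, and $\|F\|_{L^p(\nu)}\le(Cp)^r\|F\|_{L^2(\nu)}$ for $F\in\cP_r$ and $p\ge2$.
\end{fact}

For log-concave $\nu$, let $\cD=\partial_s-\frac12\Delta+\nabla V_s\cdot\nabla$. The heat equation gives $\cD Q_sg=0$ and
\begin{equation}\label{eq:calc}
\frac d{ds}\int w\,d\nu_s=\int\cD w\,d\nu_s,\qquad
\cD|w|^2=2\ip{w,\cD w}-|\nabla w|^2,\qquad
\cD\nabla w=\nabla\cD w-\nabla^2V_s\nabla w .
\end{equation}
Integration by parts, Cauchy--Schwarz and Bochner's formula give, with all integrals against $\nu_s$,
\begin{equation}\label{eq:bochner}
\Big(\int|\nabla w|^2\Big)^2\le\int|w|^2\cdot\int\big(|\nabla^2w|^2+\ip{\nabla w,\nabla^2V_s\nabla w}\big).
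\end{equation}
We use these formulas for $Q_sg$ with $g$ smooth and compactly supported, where they are justified in \cite[Section 2]{KP23}. We also use them for smooth tensor fields whose derivatives grow polynomially, where the exponential tails of $\nu_s$ remove all boundary terms.

The next lemma iterates the Poincar\'e inequality on Appell polynomials, a device also used in \cite{LL22}.

\begin{lemma}\label{lem:deriv}
Let $\nu$ be log-concave and $l\ge1$. The following bounds hold pointwise.
\begin{enumerate}
\item[(a)] $|\nabla^l\partial_v\log\nu_s|\le l!$ for $s\ge1$ and unit vectors $v$.
\item[(b)] If $g>0$ and $\sup g\le e^M\inf g$ with $M\ge2$, then $|\nabla^l\log Q_1g|\le l!\,(CM)^l$.
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling take $s=1$. Fix $y$ and let $\E$ refer to the posterior at $y$, which is $1$-SLC. Let $\Psi_l(x)$ be the $l$-th derivative at $z=0$ of $e^{\ip{z,x}}/\E e^{\ip{z,X}}$. Then $\nabla^lQ_1g(y)=\E[g\Psi_l]$ and $\E\Psi_l=0$. For a symmetric tensor $H$ with slices $H_a$, we have $\partial_a\ip{H,\Psi_l}=l\ip{H_a,\Psi_{l-1}}$. The Poincar\'e inequality and induction give $\E\ip{H,\Psi_l}^2\le l!^2|H|^2$.

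Now $\partial_v\log\nu_1(y)=\E\ip{v,X}-\ip{v,y}$ and $\Var\ip{v,X}\le1$. This proves (a) for $l\ge2$, and $l=1$ is in Fact~\ref{fact}.

For (b), $\|g\|_{M/(M-1)}\le e\,\E g$. H\"older's inequality and Fact~\ref{fact} then give $|\nabla^lQ_1g|\le l!(CM)^lQ_1g$. By the Fa\`a di Bruno formula, $|\nabla^l\log Q_1g|/l!$ is at most the coefficient of $z^l$ in $-\log(1-\sum_{j\ge1}(CMz)^j)$, which is at most $(2CM)^l$.
\end{proof}

\subsection{From polynomial scores to a sampler}

Sections~\ref{sec:back}--\ref{sec:score} prove the following proposition.

\begin{proposition}\label{prop:score}
Let $\mu^1,\dots,\mu^k$ be $\kappa$-SLC with means of norm at most $R$. Let $\rho\le e^{L_0}\sum_i\mu^i$ be a nonzero positive measure of mass at most $1$, where $L_0\ge0$, and let $p=\rho*\gamma_1$. For every $A\ge1$, each coordinate of $\nabla\log p$ is within $e^{-A}$ in $L^2(p)$ of a polynomial of degree $(\Theta(L_0+A))^{O(k^2)}$.
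\end{proposition}

We combine it with the usual reduction, in the information-theoretic form of \cite{RP25}.

\begin{lemma}\label{lem:sampler}
Let $q=\mu*\gamma_1$ have second moment at most $M^2$, with $M\ge1$. Let $\mathcal F$ be a space of functions with an efficiently computable basis of size $D$. Suppose that for all $s>0$, each coordinate of $\nabla\log q_s$ is within $(\eps/dM)^C$ of $\mathcal F$ in $L^2(q_s)$. Then $\poly(D,d,M,1/\eps)$ samples and time yield, with probability $0.99$, a sampler within total variation $\eps$ of $q$.
\end{lemma}

\begin{proof}
Let $T=\lceil2\sqrt d/\eps\rceil$, $h=1/\lceil4M^2/\eps^2\rceil$ and $t_l=lh$. For $X\sim q$ and $1\le l<T/h$, put $Y=X+Z/\sqrt{t_l}$. Then
\[
a_l(Y):=\E[X\mid Y]=Y-\E[Z\mid Y]/\sqrt{t_l},\qquad \E[Z\mid Y]=-\nabla\log q_{1/t_l}(Y)/\sqrt{t_l}.
\]
Clip each coordinate of $Z$ to $[-B,B]$, where $B=C\sqrt{\log(dM/\eps)}$. This changes its regression function by $O(e^{-B^2/4})$ in $L^2$. Regress it on $\mathcal F$ by least squares with $N$ samples, and clip the fitted function to $[-B,B]$. By \cite[Theorem 11.3]{GKKW02}, the expected squared error is at most $CB^2D\log(eN)/N$ plus $8$ times the squared distance from the regression function to $\mathcal F$. So for polynomial $N$, Markov's inequality gives with probability $0.99$ estimates $\hat a_l$ satisfying $h\sum_{l\ge1}\E|a_l-\hat a_l|^2\le\eps^2/4$.

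The sampler starts at $\theta_0=0$, iterates $\theta_{l+1}=\theta_l+h\,\hat a_l(\theta_l/t_l)+\sqrt hZ_l$ with zero drift at $l=0$, and outputs $\theta_{T/h}/T$. Compare it with the process $\theta_{l+1}=\theta_l+hX+\sqrt hZ_l$, whose output has law $q_{1/T}$. By the chain rule, the KL divergence of this process from the sampler is
\[
\sum_l\Big(\tfrac h2\E|X-\hat a_l|^2-\mathrm{MI}(X;\theta_{l+1}\mid\theta_0,\dots,\theta_l)\Big).
\]
By the I-MMSE identity \cite{GSV05}, the mutual information equals $\frac12\int_{t_l}^{t_{l+1}}\mathrm{mmse}(t)\,dt\ge\frac h2\mathrm{mmse}(t_{l+1})$. The sum telescopes to at most $hM^2/2+\eps^2/8\le\eps^2/4$. Pinsker's inequality and $\mathrm{TV}(q,q_{1/T})\le\mathrm{TV}(\gamma_1,\gamma_{1+1/T})\le\sqrt d/T$ finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
After division by $\sqrt{1+s}$, the measure $q_s$ is again a $(k,\kappa,R)$-mixture convolved with $\gamma_1$. Apply Proposition~\ref{prop:score} with $L_0=0$ and $A=C\log(d\kappa R/\eps)$. Then apply Lemma~\ref{lem:sampler} with $\mathcal F=\cP_r$, $r=\Lambda^{O(k^2)}$ and $M^2=R^2+2\kappa d$.
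\end{proof}

\section{Carrying smallness backwards under one measure}\label{sec:back}

\begin{lemma}\label{lem:back}
Let $\nu$ be a $\beta$-SLC density on $\R^d$, and let $\xi=g\nu$ with $\|g\|_{L^2(\nu)}\le1$. If $T\ge C\beta d$ and $0<s\le T$, then
\[
\|\xi_s\|\le C\|\xi_T\|^{\vartheta/4},\qquad\text{where}\quad\vartheta=\frac{\log(1+s/\beta)}{\log(1+T/\beta)}.
\]
\end{lemma}

\begin{proof}
Put $f=Q_sg$, $h(s)=\int f^2d\nu_s$ and $E(s)=\int|\nabla f|^2d\nu_s$. Suppose first that $g\neq0$ is smooth and compactly supported. By \eqref{eq:calc} and \eqref{eq:bochner}, $h'=-E$ and
\[
E'=-\int\big(|\nabla^2f|^2+2\ip{\nabla f,\nabla^2V_s\nabla f}\big)d\nu_s\le-\frac{E^2}h-\frac E{\beta+s}.
\]
Hence $(\beta+s)E/h$ is nonincreasing, which means that $\log h$ is convex in $\log(1+s/\beta)$. Since $h\le1$, we get $h(s)\le h(T)^\vartheta$. This extends by density to every $g$ in the unit ball of $L^2(\nu)$.

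Translate so that $\nu$ is centered. Jensen's inequality gives $\nu_T\ge e^{-\beta d/2T}\gamma_T\ge c\gamma_T$. Minkowski's inequality and concentration give $\|\xi_T/\gamma_T\|_{L^3(\gamma_T)}\le\int|g|e^{|x|^2/T}d\nu\le C$. Therefore
\[
h(T)=\int\frac{\xi_T^2}{\nu_T}\le\|\xi_T\|^{1/2}\Big(\int\frac{|\xi_T|^3}{\nu_T^2}\Big)^{1/2}\le C\|\xi_T\|^{1/2}.
\]
Finally, $\|\xi_s\|\le h(s)^{1/2}$.
\end{proof}

\section{Comparing components at a given noise level}

For $S\subseteq[k]$ put $\mu^S=\sum_{i\in S}\mu^i$. We measure distances between components by
\[
\delta_s(i,j)=W_2(\mu^i_s,\mu^j_s)/\sqrt s .
\]
This is a pseudometric, and it is continuous and nonincreasing in $s$. The goal of this section is the following dichotomy.

\begin{proposition}\label{prop:dich}
Let $\mu^1,\dots,\mu^k$ be $\kappa$-SLC.
\begin{enumerate}
\item[(a)] Let $\frac12\le s\le s'\le(1+\tau)s$ and $D\ge1$. If $S$ has $\delta_{s'}$-diameter at most $D$, then $\mu^S_s\le\exp(\Theta^CD^2)\,\pi$ for some $6\kappa s$-SLC density $\pi$.
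\item[(b)] If $s\ge1$ and $\delta_s(i,j)\ge D$ for all $i\in S$ and $j\in S'$, then $\int\min(\mu^S_s,\mu^{S'}_s)\le k^2e^{-D^2/16\kappa}$.
\end{enumerate}
\end{proposition}

Note that in (a) closeness is assumed only at the higher noise level $s'$.

\subsection{Distances cannot collapse quickly}

\begin{lemma}\label{lem:slow}
For log-concave probability measures $\mu,\mu'$ and $0<s'\le1+\tau$,
\[
I(\mu_1\|\mu'_1)\le2+2\tau^{-2}W_2^2(\mu_{s'},\mu'_{s'}).
\]
\end{lemma}

\begin{proof}
For $t\ge1$ write $\mu'_t=e^{-V'_t}$, $\phi=\log(\mu_t/\mu'_t)$, $N_l=\|\nabla^l\phi\|_{L^2(\mu_t)}$ and $I(t)=N_1^2$. With $\cD$ defined from $\mu$, we have $\cD\phi=-\frac12|\nabla\phi|^2$ and $\cD\nabla\phi=-\nabla^2V'_t\nabla\phi$. So \eqref{eq:calc} gives the known identities (see \cite{Wib25})
\[
\frac d{dt}\KL(\mu_t\|\mu'_t)=-\frac I2,\qquad I'=-N_2^2-2\int\ip{\nabla\phi,\nabla^2V'_t\nabla\phi}\,d\mu_t\ge-N_2^2-2I .
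\]

Let $n=\lceil\log_24d\rceil$. We claim that $N_2\le3nN_1$ whenever $N_1\ge1$. Applying \eqref{eq:bochner} to $\nabla^l\phi$ gives $N_{l+1}^2\le N_l(N_{l+2}+N_{l+1})$, that is,
\[
N_{l+2}/N_{l+1}\ge N_{l+1}/N_l-1 .
\]
If the claim failed, the first $n$ ratios would all be at least $2n$, so $N_{n+1}\ge(2n)^n$. But Lemma~\ref{lem:deriv}(a) gives $N_{n+1}\le2\sqrt d\,n!$, a contradiction.

Thus $I'\ge-(9n^2+2)I$ while $I\ge1$. If $I(1)>2$, the choice of $\tau$ ensures $I\ge I(1)/2$ on $[1,1+3\tau]$. Hence
\[
\frac{\tau I(1)}4\le\frac12\int_{1+2\tau}^{1+3\tau}I\le\KL(\mu_{1+2\tau}\|\mu'_{1+2\tau})\le\frac{W_2^2(\mu_{1+\tau},\mu'_{1+\tau})}{2\tau}.
\]
The last step is joint convexity of KL along an optimal coupling. Since $W_2$ does not increase under convolution, the lemma follows.
\end{proof}

\subsection{A strongly log-concave envelope}

\begin{lemma}\label{lem:env}
Let $\nu=e^{-V}$ be a probability density with $0\preceq\nabla^2V\preceq\Id$. Let $(V^j)$ be a family of functions that includes $V$. Suppose that $a\in L^1(\nu)$ is nonnegative and that for all $j,x,z$,
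\[
V^j(x+z)\ge V(x)+\ip{\nabla V(x),z}+|z|^2/2\beta-a(x).
\]
Then there is a $\beta$-SLC density $\pi$ with $e^{-V^j}\le e^{(1+\beta)\E_\nu a}\,\pi$ for all $j$.
\end{lemma}

\begin{proof}
Let $U(y)$ be the supremum over $x$ of the right side of the hypothesis, evaluated at $z=y-x$. Then $U-|y|^2/2\beta$ is convex and $V-a\le U\le V^j$ for all $j$. Let $\pi=e^{-U}/\mathcal Z$. At any point $x$ where $U$ is differentiable,
\[
U(x)+\ip{\nabla U(x),z}\le U(x+z)\le V(x)+\ip{\nabla V(x),z}+|z|^2/2 .
\]
Optimizing over $z$ gives $|\nabla U-\nabla V|^2\le2(V-U)\le2a$. By the log-Sobolev inequality for $\pi$,
\[
\log\mathcal Z-\E_\nu a\le\KL(\nu\|\pi)\le\tfrac\beta2\E_\nu|\nabla U-\nabla V|^2\le\beta\,\E_\nu a .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dich}]
(a) Rescale so that $s=1$. The densities $\mu^j_1=e^{-V^j}$, $j\in S$, then satisfy $\Id/3\kappa\preceq\nabla^2V^j\preceq\Id$. Let $\nu=e^{-V}$ be one of them. By strong convexity, the hypothesis of Lemma~\ref{lem:env} holds with $\beta=6\kappa$ and
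\[
a=\max_j(V-V^j)+3\kappa\max_j|\nabla V-\nabla V^j|^2 .
\]
The first term has mean at most $\log\E_\nu\sum_je^{V-V^j}\le\log k$. Each function $|\nabla V-\nabla V^j|$ is $1$-Lipschitz, and by Lemma~\ref{lem:slow} its second moment is at most $2+4\tau^{-2}D^2$. Concentration bounds the mean of the second term by $C\kappa(\tau^{-2}D^2+\kappa\log2k)$. So $\E_\nu a\le\Theta^CD^2$, which proves (a).

(b) Let $b=\int\sqrt{\mu^i_s\mu^j_s}$ and $\rho=\sqrt{\mu^i_s\mu^j_s}/b$. Then $\KL(\rho\|\mu^i_s)+\KL(\rho\|\mu^j_s)=-2\log b$. The transport inequality and the triangle inequality give $W_2^2(\mu^i_s,\mu^j_s)\le-8(\kappa+s)\log b$. Use $\kappa+s\le2\kappa s$ and sum over pairs.
\end{proof}

\section{Polynomial approximation under a mixture}

Let $\mu^1,\dots,\mu^k$ be $\kappa$-SLC with means of norm at most $R$. Fix functions $g_i$ with $\|g_i\|_{L^2(\mu^i_1)}\le1$. For $s\ge1$ put
\[
\zeta^S_s=\Big(\sum_{i\in S}g_i\mu^i_1\Big)*\gamma_{s-1}.
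\]
We prove the dual form of Theorem~\ref{thm:approx}.

\begin{proposition}\label{prop:dual}
Let $0<\eta\le\tau$, $A\ge1$ and $B=\Theta^C/\eta$. If $\zeta^{[k]}_1$ annihilates $\cP_r$ for some $r\ge2B^kA$, then $\|\zeta^{[k]}_{1+\eta}\|\le e^{-A}$.
\end{proposition}

We first record that distant components cannot cancel. By Cauchy--Schwarz, $\int(\zeta^S_s)^2/\mu^S_s\le k$, and so $\int_W|\zeta^S_s|\le(k\,\mu^S_s(W))^{1/2}$ for every set $W$. Suppose that $S$ and $S'$ are disjoint and at $\delta_s$-distance at least $D$. On $W=\{\mu^S_s\ge\mu^{S'}_s\}$ use $|\zeta^S_s|\le|\zeta^{S\cup S'}_s|+|\zeta^{S'}_s|$. Both $\mu^{S'}_s(W)$ and $\mu^S_s(W^c)$ are bounded by Proposition~\ref{prop:dich}(b). Hence
\begin{equation}\label{eq:split}
\|\zeta^S_s\|\le\|\zeta^{S\cup S'}_s\|+2k^{3/2}e^{-D^2/32\kappa}.
\end{equation}

Let $M^2=R^2+\kappa d$ and $s^*=C\kappa dM^2$. The next lemma is the main induction.

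\begin{lemma}\label{lem:induct}
For every nonempty $S$ and every $A\ge1$, if $\|\zeta^S_{s^*}\|\le\exp(-B^{|S|}A)$, then $\|\zeta^S_{1+\eta}\|\le e^{-A}$.
\end{lemma}

\begin{proof}
Induct on $|S|$. Put $A'=2B^{|S|-1}A$, and define $D$ by $2k^{3/2}e^{-D^2/32\kappa}=\frac12e^{-A'}$. Let $s\ge1$ be the least level at which $S$ has $\delta_{(1+\eta)s}$-diameter at most $kD$, and put $s'=(1+\eta)s$. Since $W_2(\mu^i,\mu^j)\le2M$, we have $s\le4M^2$.

By Proposition~\ref{prop:dich}(a), $\mu^S_s\le e^L\pi$, where $\pi$ is $6\kappa s$-SLC and $L\le\Theta^{O(1)}A'$. So $\zeta^S_s=g\pi$ with $\|g\|^2_{L^2(\pi)}\le ke^L$. Apply Lemma~\ref{lem:back} to $\pi$, with times $\eta s$ and $T=s^*-s$. Its exponent satisfies $\vartheta\ge\eta/(12\kappa\log s^*)\ge\eta/\Theta^{O(1)}$. The implied constants do not depend on $B$. So if the constant in the definition of $B$ is large enough,
\[
\|\zeta^S_{s'}\|\le C\sqrt{ke^L}\,\exp(-\vartheta BA'/8)\le\tfrac12e^{-A'}.
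\]
If $s=1$, we are done. This covers the case $|S|=1$.

If $s>1$, then by continuity the $\delta_{s'}$-diameter of $S$ equals $kD$. The graph joining indices at distance less than $D$ is therefore disconnected. Split $S$ into nonempty sets $S_1,S_2$ at distance at least $D$. By \eqref{eq:split}, $\|\zeta^{S_j}_{s'}\|\le e^{-A'}$ for $j=1,2$. Convolution contracts $\|\cdot\|$, so the same bound holds at level $s^*$. As $A'\ge B^{|S_j|}\cdot2A$, induction gives $\|\zeta^{S_j}_{1+\eta}\|\le e^{-2A}$. Add the two bounds.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dual}]
Let $\xi=\zeta^{[k]}_1$ and $T=s^*-1$. We have
\[
\|\xi_T\|^2\le\int\frac{\xi_T^2}{\gamma_T}=\iint e^{\ip{x,y}/T}\,d\xi(x)\,d\xi(y).
\]
Expand the exponential. The terms of order at most $r$ vanish, and Cauchy--Schwarz bounds the rest by
\[
k\sum_{j>r}\int\frac{|x|^{2j}}{j!\,T^j}\,d\mu^{[k]}_1\le ke^{-2r}\int e^{e^2|x|^2/T}d\mu^{[k]}_1\le2k^2e^{-2r}.
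\]
Now apply Lemma~\ref{lem:induct} with $S=[k]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
We may assume $\eta\le\tau$, since otherwise $P_\eta u=P_\tau(P_{\eta-\tau}u)$. The distance from $P_\eta u$ to $\cP_r$ is the supremum of $\int gP_\eta u\,dq$ over unit vectors $g\in L^2(q)$ orthogonal to $\cP_r$. This integral is at most $\|(gq)_\eta\|$. Apply Proposition~\ref{prop:dual} with $g_i=\lambda_ig$.
\end{proof}

\section{Existence of a polynomial score}\label{sec:score}

\subsection{Removing a part with small overlap}

\begin{lemma}\label{lem:remove}
Let $p,p'$ be convolutions with $\gamma_1$ of positive measures of mass at most $1$. Then
\[
\int|\nabla\log(p+p')-\nabla\log p|^2\,dp\le Cd\,\Big(\int\min(p,p')\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
The difference of scores is $\frac{p'}{p+p'}(\nabla\log p'-\nabla\log p)$, and $p\,(\frac{p'}{p+p'})^2\le\min(p,p')$. Each score is a conditional expectation of $-Z$, so its fourth moment under its own measure is at most $3d^2$. Apply Cauchy--Schwarz.
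\end{proof}

\subsection{The score of a dominated measure is almost a convolution}

\begin{lemma}\label{lem:range}
Let $\pi$ be a log-concave probability measure, let $\rho\le e^L\pi$ have mass in $(0,1]$, with $L\ge0$, and put $p=\rho_1$ and $\nu=\pi_1$. Let $n\ge C(L+\log4d)$ be an integer and $0<\eta\le c/n^4$. For each coordinate $a$ there is a function $u$ with
\[
\|\partial_a\log p-P_\eta u\|^2_{L^2(p)}\le e^{-n/3},\qquad\|u\|_{L^4(\nu_\eta)}\le e^n.
\]
\end{lemma}

\begin{proof}
Let $f=\partial_a\log(p+e^{-n}\nu)$. By Lemma~\ref{lem:remove}, $\|\partial_a\log p-f\|^2_{L^2(p)}\le Cde^{-n/2}$. The ratio $(p+e^{-n}\nu)/\nu$ is the posterior mean under $\pi$ of $d\rho/d\pi+e^{-n}$, whose values vary by a factor of at most $e^{2n}$. So Lemma~\ref{lem:deriv} gives, with $M=Cn^2$,
\[
\|f\|_{L^4(\nu)}\le Cn,\qquad|\nabla^lf|\le CnM^l\quad(1\le l\le n).
\]

From now on $Q_s$ and $\cD$ refer to $\nu$. Put $K=P_\eta Q_\eta$, and define
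\[
[w]_{j,s}=\max_{0\le l\le j}M^{-l}\|\nabla^lw\|_{L^2(\nu_s)}.
\]
We work with smooth functions whose derivatives of every positive order are bounded. This class contains $f$ and is preserved by $P_s$. It is also preserved by $Q_s$, uniformly for $s\le1$, because $Q_s$ is the transition operator of a diffusion whose drift $b_s=\nabla\log\nu_s$ lies in the class by Lemma~\ref{lem:deriv}(a). We claim that
\begin{equation}\label{eq:contract}
[(\Id-K)w]_{j-1,0}\le e^{-1}[w]_{j,0}\qquad(1\le j\le n).
\end{equation}

Let $w_s=Q_sw$ and $H=\sup_{s\le\eta}[w_s]_{j,s}$. For $l\le j$ put $e_l=\nabla^lw_s-Q_s\nabla^lw$, which vanishes at $s=0$. Then $\cD e_l=\nabla^l(b_s\cdot\nabla w_s)-b_s\cdot\nabla\nabla^lw_s$. In the Leibniz expansion, a term with $i$ derivatives on $b_s$ has norm at most $i!\,|\nabla^{l-i+1}w_s|$. Indeed, Lemma~\ref{lem:deriv}(a) bounds by $i!$ the operator norm of the map $v\mapsto\nabla^i\ip{v,b_s}$. Hence
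\[
\|\cD e_l\|_{L^2(\nu_s)}\le\sum_{i=1}^l\binom li\,i!\,M^{l-i+1}H\le M^{l+1}H .
\]
By \eqref{eq:calc}, $\frac d{ds}\|e_l\|^2\le2\|e_l\|\,\|\cD e_l\|$, so $\|e_l\|\le\eta M^{l+1}H$ for $s\le\eta$. This gives $H\le[w]_{j,0}+\eta MH$, and thus $H\le2[w]_{j,0}$.

Next, $0\preceq K\preceq\Id$ on $L^2(\nu)$. The Poincar\'e inequality for the posterior gives
\[
\|(\Id-K)v\|^2\le\ip{v,(\Id-K)v}=\E\,\Var(v(X)\mid X+\sqrt\eta Z)\le\eta\|\nabla v\|^2 .
\]
Since $\nabla^l(\Id-K)w=(\Id-K)\nabla^lw-P_\eta e_l$, with $e_l$ taken at $s=\eta$, we obtain $[(\Id-K)w]_{j-1,0}\le(\sqrt\eta M+2\eta M)[w]_{j,0}$. This proves \eqref{eq:contract}.

Iterating, $\|(\Id-K)^nf\|_{L^2(\nu)}\le Cne^{-n}$. Put $u=Q_\eta\sum_{i<n}(\Id-K)^if$. Then $f-P_\eta u=(\Id-K)^nf$ and $\|u\|_{L^4(\nu_\eta)}\le Cn2^n\le e^n$. As $p\le e^L\nu$, the lemma follows.
\end{proof}

\subsection{Putting the components together}

\begin{proof}[Proof of Proposition~\ref{prop:score}]
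Write $\rho=\sum_i\rho^i$ with $0\le\rho^i\le e^{L_0}\mu^i$, and put $p^S=\sum_{i\in S}\rho^i_1$. Let $\Gamma=\Theta(L_0+A)$, $s'=1+\tau/4$ and $s=s'/(1+\tau)$. Then $\frac12\le s\le1-\tau/2$.

\emph{Choosing groups.} Let $t_j=\Gamma^{C_1j}$ for $1\le j\le k+1$, with $C_1$ a large constant. Join two indices when their $\delta_{s'}$-distance is at most $t_j$. The partitions into connected components become coarser as $j$ grows, so two consecutive ones coincide, say at $j$ and $j+1$. Call their parts \emph{groups}. Each group has diameter at most $kt_j$, and distinct groups are more than $t_{j+1}$ apart.

By Proposition~\ref{prop:dich}(a), each group $S$ has a log-concave density $\pi^S$ with $\sum_{i\in S}\rho^i_s\le e^L\pi^S$, where $L=\Gamma^{O(1)}t_j^2$. Put $n=\lceil\Gamma^{C_0}t_j^2\rceil$, with $C_0$ a large constant that does not depend on $C_1$. Then choose $C_1$ so that $t_{j+1}^2\ge10^3\kappa n$. Let $\eta=c\tau/n^4$ and $\nu^S=\pi^S_{1-s+\eta}$.

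Fix a coordinate $a$, and ignore groups with $p^S=0$. Lemma~\ref{lem:range}, after rescaling by $\sqrt{1-s}$, gives functions $u^S$ with
\[
\|\partial_a\log p^S-P_\eta u^S\|^2_{L^2(p^S)}\le(2/\tau)e^{-n/3},\qquad\|u^S\|_{L^4(\nu^S)}\le e^{2n}.
\]
By Proposition~\ref{prop:dich}(b), $\int\min(p^S,p-p^S)\le e^{-n}$. Lemma~\ref{lem:remove} therefore gives
\begin{equation}\label{eq:local}
\|\partial_a\log p-P_\eta u^S\|_{L^2(p^S)}\le e^{-n/7}.
\end{equation}

\emph{Duality.} Let $r=\lceil40n(\Theta^C/\eta)^k\rceil$. Since $n=\Gamma^{O(k)}$, we have $r=\Gamma^{O(k^2)}$. Let $g$ be a unit vector of $L^2(p)$ orthogonal to $\cP_r$, and put $\xi^S=gp^S$. The functions $g_i=e^{-L_0/2}g\rho^i_1/\mu^i_1$ have norm at most $1$ in $L^2(\mu^i_1)$. Apply Proposition~\ref{prop:dual} with exponent $20n$, followed by \eqref{eq:split} at level $1+\eta\le s'$. This gives $\|\xi^S_\eta\|\le e^{-10n}$ for every group.

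Also $\int(\xi^S_\eta)^2/\nu^S\le e^L$. By H\"older's inequality,
\[
\Big|\int P_\eta u^S\,d\xi^S\Big|=\Big|\int u^S\,d\xi^S_\eta\Big|\le\|u^S\|_{L^4(\nu^S)}\,\|\xi^S_\eta\|^{1/2}e^{L/4}\le e^{-n}.
\]
Adding this to \eqref{eq:local} and summing over groups yields $|\int g\,\partial_a\log p\,dp|\le2ke^{-n/7}\le e^{-A}$. The supremum of the left side over $g$ is the distance from $\partial_a\log p$ to $\cP_r$.
\end{proof}

\section{Clustering via polynomial canonical correlations}

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
Let $Y=X+Z_1/\sqrt3$ and $Y'=Y+Z_2/\sqrt3$, with independent $Z_1,Z_2\sim\gamma_1$. On $\cP_r$ consider the quadratic forms
\[
\E F(Y)^2\qquad\text{and}\qquad\mathcal E(F)=\min_{G\in\cP_r}\E(F(Y)-G(Y'))^2 .
\]
The algorithm computes their empirical versions. It takes the $k$ generalized eigenvectors $\Phi=(F_1,\dots,F_k)$ of $\mathcal E$ with smallest eigenvalues, orthonormal for the first form, and clusters by $\Phi(Y)$.

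\emph{Sampling error.} Given $J$, the pair $(Y,Y')$ is log-concave. So every polynomial $H(Y,Y')$ of degree $r$ satisfies $\E H^4\le C^r\lambda^{-1}(\E H^2)^2$. Apply Chebyshev's inequality to the entries of the Gram matrix of an orthonormal basis. With $d^{O(r)}$ samples, both forms are estimated within a factor $1\pm0.1$, with probability $0.99$.

\emph{There are $k$ small eigenvalues.} Let $u_i$ be the indicator of $\{\mathsf c=i\}$. By Jensen's inequality, $P_{2/3}u_i(Y)$ and $P_{1/3}u_i(Y')$ each approximate $\mathbf 1_{J=i}$ with squared error, summed over $i$, at most $2\delta$. By Theorem~\ref{thm:approx} and scaling, there are polynomials in $Y$, and polynomials in $Y'$, of degree $r$ that do the same with error $6\delta$. The variables $\mathbf 1_{J=i}/\sqrt{\lambda_i}$ are orthonormal. So there is a $k$-dimensional space on which $\mathcal E(F)\le C(\delta/\lambda)\E F^2$. By the min--max principle, $\sum_j\mathcal E(F_j)\le Ck\delta/\lambda$.

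\emph{The eigenvectors identify the components.} For $\beta$-SLC $\nu$, \eqref{eq:calc} and the Poincar\'e inequality give $\frac d{ds}\Var_{\nu_s}Q_sg\le-(\beta+s)^{-1}\Var_{\nu_s}Q_sg$. Hence $\Var_{\nu_s}Q_sg\le\frac\beta{\beta+s}\Var_\nu g$, and by density this holds on $L^2(\nu)$. Applied to each component, it yields
\[
\mathcal E(F)\ge\E\,\Var(F(Y)\mid Y',J)\ge(5\kappa)^{-1}\E\,\Var(F(Y)\mid J).
\]
Put $c_i=\E[\Phi(Y)\mid J=i]$. Then $\omega:=\E|\Phi(Y)-c_J|^2\le Ck\kappa\delta/\lambda$, and $\sum_i\lambda_ic_ic_i^\top\succeq(0.9-\omega)\Id\succeq\Id/2$. The square matrix with columns $\sqrt{\lambda_i}c_i$ thus has least singular value at least $1/\sqrt2$. It follows that $|c_i-c_j|^2\ge\frac12(\lambda_i^{-1}+\lambda_j^{-1})\ge2$ for $i\ne j$.

Draw $O(\log(2k)/\lambda)$ fresh points. By the assumption on $\delta$, with probability $0.95$ they meet every component and all satisfy $|\Phi(Y)-c_J|\le0.1$. Among their images choose a maximal set with pairwise distances above $1$. It contains exactly one representative of each component. Assigning $\Phi(Y)$ to the nearest representative is correct whenever $|\Phi(Y)-c_J|\le1/2$, so the error is at most $4\omega$.
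\end{proof}

\section{Many translates of a few shapes}

Here we use piecewise polynomials on Voronoi cells, as in \cite{GKL25}. The difficulty is that a distant component leaks a little mass into each cell, and polynomials can be very large on that mass. We handle this by including the leaked mass in the envelope. The cells come from list-decodable mean estimation.

\begin{fact}[\cite{KSS18,DHPT25}]
Suppose that a distribution has a component of weight at least $\lambda$ whose centered one-dimensional marginals are sub-Gaussian with variance proxy $\sigma^2$. In time $(2d/\lambda)^{\poly\log(2/\lambda)}$ one can compute a list of $O(1/\lambda)$ points which, with probability $2/3$, contains a point within $\sigma\,\poly\log(2/\lambda)$ of the mean of that component.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Repeat this procedure $O(\log(2/\lambda))$ times and merge the lists. With probability $0.99$, every mean is within $t/20$ of the list, for some $t=\Lambda^{O(1)}$ that we may enlarge. Discard list points of norm above $R+t$. Let $\mathcal F$ consist of the functions that are polynomials of degree $r$ on each Voronoi cell. By Lemma~\ref{lem:sampler}, it suffices to approximate the score on one cell $W$ at one noise level, with error $\exp(-\Lambda^{C})$.

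Move the center of $W$ to the origin, and rescale so that the total noise has variance $2$. Continue to call the mixture $q$. Each component is now $\nu(\cdot-m)*\gamma_1$, where $\nu=e^{-V}$ is one of $k$ centered densities with $\Id/3\kappa\preceq\nabla^2V\preceq\Id$. Some list point $\hat m$ has $|\hat m-m|\le t/10$.

Call the component \emph{far} if $|m|\ge t$. In that case put $\theta=1/(100\kappa)$ and $\ell=-\theta\hat m$. For $x\in W$ we have $\ip{x-m,\hat m}\le(|\hat m-m|^2-|m|^2)/2\le-|m|^2/3$. So the factor
\[
\exp\big(\ip{\ell,x-m}-\theta|m|^2/3\big)
\]
is at least $1$ on $W$. Multiply each far component by its factor, and call the resulting measure $p$. Then $p\ge q$ on $W$. By concentration, a modified component has mass at most $e^{-\theta|m|^2/4}$.

\emph{The scores of $p$ and $q$ agree on $W$.} Let $p^{\rm far}$ be the far part of $p$. The score of every component, modified or not, is bounded by $H(x)=|x|+\poly(d,R,t,\kappa)$. On $W$ the posterior weight of the far components is at most $p^{\rm far}/p$ under both $p$ and $q$. Hence $|\nabla\log q-\nabla\log p|\le4Hp^{\rm far}/p$ there, and
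\[
\int_W|\nabla\log q-\nabla\log p|^2dq\le16\int H^2dp^{\rm far}\le\poly(d,R,t,\kappa)\,e^{-\theta t^2/4}.
\]

\emph{The measure $p$ is dominated.} Each component of $p$ equals $e^{-V^*}*\gamma_1$, where
\[
V^*(y)=V(y-v)-\ip{\ell,y-v}+b,\qquad v=m+\ell .
\]
Here $b=\theta|m|^2/3-|\ell|^2/2$ for far components, and $\ell=0$, $b=0$ for the others. Let $\beta=100/\theta$. Strong convexity of $V$ at $x$ gives
\[
V^*(x+z)\ge V(x)+\ip{\nabla V(x),z}+\frac{|z|^2}{2\beta}-\Big(\ip{\nabla V(x),v}+\ip{\ell,x}+3\kappa|\ell|^2+\frac{|v|^2}\beta-b\Big).
\]
So for each shape $\nu$, Lemma~\ref{lem:env} applies with
\[
a(x)=t^2+\max\big(\ip{\nabla V(x),v}+\ip{\ell,x}-\theta|m|^2/4\big),
\]
where the maximum runs over the components of that shape and over $m=0$. The function $\ip{\nabla V,v}+\ip{\ell,x}$ has mean zero under $\nu$ and is $3|m|$-Lipschitz. Each term of the maximum therefore has exponential moment at most $1$ at parameter $c/\kappa^2$. It follows that $\E_\nu a\le t^2+C\kappa^2\log(2/\lambda)$.

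Thus $p=\rho*\gamma_1$ with $\rho\le e^L\sum_{i\le k}\pi^i$, where $L=\Lambda^{O(1)}$ and each $\pi^i$ is $\beta$-SLC. Since $e^L\pi^i$ dominates a centered density, the transport inequality bounds the norm of its mean by $\sqrt{2\beta L}$. Proposition~\ref{prop:score} approximates $\nabla\log p$ in $L^2(p)$, and hence in $L^2(q\mathbf 1_W)$, with degree $\Lambda^{O(k^2)}$.
\end{proof}

\section{Quasi-polynomially many samples are necessary}\label{sec:lower}

\begin{proposition}\label{prop:lower}
For large $d$ there is a family of equal-weight $(2,2,1)$-mixtures $\frac12(\mu^++\mu^-)$ with the following properties. The two components share all moments of degree below $c\log d$, and $\int\min(\mu^+_1,\mu^-_1)\le\exp(-d^c)$. Clustering this family with error $0.1$ requires $d^{\Omega(\log d)}$ samples. So does the task of Theorem~\ref{thm:learn} for $k=\kappa=2$ and $\eps=0.1$.
\end{proposition}

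\begin{proof}
Let $m=\lfloor d^{1/8}\rfloor$, $r=\lfloor c\log m\rfloor$ and $N=\binom mr=d^{\Omega(\log d)}$. For uniform signs $\sigma_S$, define on $\R^m$
\[
\psi_\sigma(x)=m^{-2}N^{-1/2}\sum_{|S|=r}\sigma_S\prod_{i\in S}\tanh x_i .
\]
By Hoeffding's inequality and a union bound over vertices, with probability $1-o(1)$ the underlying multilinear polynomial is bounded by $3m^{-3/2}$ on $[-1,1]^m$. Condition on this event. Its partial derivatives obey the same bound, so $\|\nabla^2\psi_\sigma\|_{\rm op}\le3m^{-1/2}$ and $(1\pm\psi_\sigma)\gamma_1$ is $2$-SLC. Let $\mu^\pm$ be the product of $m^7$ copies, padded with Gaussian coordinates. Moments of degree below $r$ are Gaussian because $\tanh$ is odd.

Adding noise turns each block into $(1\pm\bar\psi)\gamma_2$, where $|\bar\psi|\le1/2$ and $\E_{\gamma_2}\bar\psi^2=m^{-4}v^r$ for an absolute constant $v\in(0,1)$. For small $c$ this is at least $m^{-5}$. So the Hellinger affinity between any two of $\mu^+_1$, $\mu^-_1$ and $\gamma_2$ is at most $e^{-cm^2}$.

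Now compare $n$ labeled samples, averaged over $\sigma$, with Gaussian samples carrying independent uniform labels. Let $\alpha=\E_{\gamma_1}\psi_\sigma^2\le1$, which does not depend on $\sigma$. The second moment of the likelihood ratio is
\[
\E_{\sigma,\sigma'}\big(1+\alpha\ip{\sigma,\sigma'}/N\big)^{nm^7}\le(1+o(1))\exp(n^2d^2/2N).
\]
For $n=o(\sqrt N/d)$ the two experiments are therefore at total variation distance $o(1)$. A clustering algorithm would distinguish them by predicting whether two fresh points have the same label. A density estimator would distinguish them because its output is close to $\gamma_2$ in only one of the two cases.
\end{proof}

\end{document}
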